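\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\sfb}{\mathsf b}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Stable blowup and touchdown for nonlinear plate equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the plate equation $\partial_t^2u+\Delta^2u=|u|^{p-1}u$ we find an open set of data, subject to no symmetry, whose solutions blow up at one point with the profile
\[
\kappa\Big(T-t+b_*|x-a|^2\big/\sqrt{|\log(T-t+|x-a|^2)|}\Big)^{-\frac2{p-1}} .
\]
The constant $b_*$ is explicit and independent of the data. In every dimension, the set is open in the energy space if $p$ is energy-subcritical, and in a higher Sobolev space if $p$ is any odd integer. The same law governs stable touchdown for the clamped MEMS plate with inertia.
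\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear plate equation}
This paper concerns singularities of real-valued solutions to
\begin{equation}\label{plate}
Pu=f(u),\qquad P:=\partial_t^2+\Delta^2+L,\qquad L:=c_1\partial_t-c_2\Delta+c_3,
\end{equation}
on a domain $\Omega\subseteq\R^d$. The constants $c_i\in\R$ are arbitrary. For $p>1$ and $\Lambda>0$ we treat the nonlinearities
\begin{align}
f(u)&=|u|^{p-1}u,\label{power}\\
f(u)&=\Lambda(1-u)^{-p},\qquad u<1.\label{mems}
\end{align}
The first gives the focusing plate (or beam) equation. For $L=0$ it conserves the energy
\[
\int_\Omega\Big(\tfrac12|\partial_tu|^2+\tfrac12|\Delta u|^2-\tfrac1{p+1}|u|^{p+1}\Big)dx,
\]
and it is energy-subcritical if $(d-4)p<d+4$. The second, with $p=2$, is the standard model of an elastic plate in an electrostatic microelectromechanical system (MEMS), see \cite{LW}. There $1-u$ is the gap between the plate and an electrode, and the closing of the gap is called touchdown.

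\subsection{Blowup solutions}
For $L=0$, equation \eqref{plate} has the spatially constant solution $\Phi(T-t)$, where
\begin{align*}
\Phi(\sigma)&=\kappa\sigma^{1-n},& n&=\tfrac{p+1}{p-1},&\kappa^{p-1}&=\tfrac{2(p+1)}{(p-1)^2}&&\text{for \eqref{power}},\\
\Phi(\sigma)&=1-\kappa\sigma^{1-n},& n&=\tfrac{p-1}{p+1},&\kappa^{p+1}&=\tfrac{\Lambda(p+1)^2}{2(p-1)}&&\text{for \eqref{mems}}.
\end{align*}
In both cases $\Phi'$ is a negative multiple of $\sigma^{-n}$ and
\begin{equation}\label{Phi}
f(\Phi)=\Phi''=-\frac n\sigma\Phi',\qquad f'(\Phi)=\frac{\Phi'''}{\Phi'}=\frac{n(n+1)}{\sigma^2},\qquad f^{(m)}(\Phi)=O\big(\sigma^{-2+(m-1)(n-1)}\big).
\end{equation}
There are two obstacles to turning $\Phi$ into a stable singularity of finite energy. First, the speed of propagation is infinite. One cannot localize to a cone, and roughness created anywhere reaches the singularity at once. Second, if $T$ is replaced by $T+x\cdot Bx$, then the matrix $B$ is invariant under scaling. It is a neutral direction that comes from no symmetry, and its fate is decided by nonlinear terms.

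\subsection{The Cauchy problem}\label{Cauchy}
Write $u[t]=(u(t),\partial_tu(t))$. We take data in a space $\cH\subseteq H^s(\Omega)\times H^{s-2}(\Omega)$, in one of four settings.
\begin{itemize}
\item[(A)] $f$ is \eqref{power}, $\Omega=\R^d$, $(d-4)p<d+4$, $s=2$, and $\cH=H^2\times L^2$.
\item[(B)] $f$ is \eqref{power}, $\Omega=\R^d$, $p$ is an odd integer, $s\ge2$ is an integer larger than $\frac d2$, and $\cH=H^s\times H^{s-2}$.
\item[(C)] $f$ is \eqref{power}, $\Omega$ is smooth and bounded, $d\le3$, $s=2$, and $\cH=H^2_0\times L^2$.
\item[(D)] $f$ is \eqref{mems}, $\Omega$ is smooth and bounded, $d\le3$, $s=4$, and $\cH=(H^4\cap H_0^2)\times H^2_0$.
\end{itemize}
In (C) and (D) the plate is clamped. Note that $s>\frac d2$ except in (A) with $d\ge4$.

The equation $Pv=0$ defines a strongly continuous group $\mathbf S(t)$ on $\cH$. In (D) this holds because $\cH$ is the domain of the generator on $H_0^2\times L^2$. For the same reason,
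\[
\mathbf z(t):=\int_0^t\mathbf S(t')(0,f(0))\,dt'
\]
is continuous with values in $\cH$. In the other settings $\mathbf z=0$. Except in (A) with $d\ge5$, the map $(u,\partial_tu)\mapsto(0,f(u)-f(0))$ is Lipschitz on bounded subsets of $\cH$, provided in (D) that $1-u$ is bounded below by a positive constant.

In (A) with $d\ge5$, fix $\bar p\ge p$ with $\frac{d+2}{d-4}<\bar p<\frac{d+4}{d-4}$ and put $\bar r=\frac{2d\bar p}{d+2}$ and $\frac2{\bar q}=\frac d2-2-\frac d{\bar r}$. Then $2\bar p<\bar q<\infty$. The Strichartz estimates for the Schr\"odinger equation \cite{KT}, applied to $\partial_tv+i\Delta v$, and Sobolev's inequality show that on short time intervals the solution of $Pv=G_1+G_2$ satisfies
\begin{equation}\label{Str}
\|v[\cdot]\|_{C_t\cH}+\|v\|_{L_t^{\bar q}L_x^{\bar r}}\lesssim\|v[0]\|_\cH+\|G_1\|_{L_t^1L_x^2}+\|G_2\|_{L_t^2L_x^{2d/(d+2)}},
\end{equation}
cf.~\cite{Pau}. In this case solutions are taken to be locally in $L_t^{\bar q}L_x^{\bar r}$.

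In all settings the contraction principle gives a unique maximal solution of the Duhamel form of \eqref{plate}, and it depends continuously on the data. It can be continued as long as $\|u[t]\|_\cH$ stays bounded and, in (D), $1-u$ stays away from zero.

\subsection{Related results}
Finite-time blowup for \eqref{power} follows from Levine's concavity method \cite{Lev}, see also Messaoudi \cite{Mes} for nonlinear damping. For touchdown in MEMS models we refer to Guo \cite{Guo} and to the survey of Lauren\c cot and Walker \cite{LW}. These arguments rest on differential inequalities and do not reveal the shape of the singularity. For the plate without inertia, Lindsay and Lega \cite{LL} found a self-similar touchdown profile by numerical and asymptotic methods. We know of no earlier description of the profile of a localized singularity of \eqref{plate}, stable or not.

Much more is known when $\Delta^2$ is replaced by $-\Delta$. Merle and Zaag \cite{MZ07} classified the profiles in one dimension. Stability of the ODE blowup in a backward light cone, without symmetry, was proved in supercritical cases by Donninger and Sch\"orkhuber \cite{DS} and by Chatzikaleas and Donninger \cite{CD}, and for all $d$ and $p$ by Ostermann \cite{Ost}. Kadar and Li \cite{KL} proved stability of whole blowup surfaces. All of this uses finite speed of propagation.

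For the semilinear heat equation, the stable profile depends on $|x|^2/((T-t)|\log(T-t)|)$, see Herrero and Vel\'azquez \cite{HV}, Bricmont and Kupiainen \cite{BK}, and Merle and Zaag \cite{MZ97}. A square root of the logarithm appears in the work of Nouaili and Zaag \cite{NZ} on a critical case of the complex Ginzburg--Landau equation. These results rely on dissipation. For a Schr\"odinger equation with a source term, Cazenave, Martel and Zhao \cite{CMZ} constructed very flat ODE blowup by a compactness argument, which does not give stability.

\section{The main result}
We may assume that $\Omega$ contains the closure of the ball $\B_{3r_0}=\{|x|<3r_0\}$, where $0<r_0\le1$. Fix $\chi\in C_c^\infty(\B_{2r_0};[0,1])$ with $\chi=1$ on $\B_{r_0}$. Fix any $g\in C^\infty(\R^d)$ which vanishes at the origin, is positive elsewhere, and has positive definite Hessian $\nabla^2g(0)$. For $\eps,T_0>0$ put
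\[
\phi_*:=T_0+\eps g,\qquad \mathbf u_*:=\big(\chi\Phi(\phi_*),-\chi\Phi'(\phi_*)\big),\qquad
b_*:=\sqrt{\frac{2n+1}{32(d+2)\,n(n+1)}}\,.
\]

\begin{theorem}\label{main}
In each of the settings (A)--(D) there are $\eps_0,M>0$ such that for $0<\eps\le\eps_0$ and $0<T_0\le\eps^M$ there is $\delta>0$ with the following property. If $\|u[0]-\mathbf u_*\|_\cH<\delta$, then the solution of \eqref{plate} has a finite lifespan $T$, and there is a point $a\in\B_{r_0/8}$ such that the statements below hold. The pair $(T,a)$ depends continuously on $u[0]$.
\begin{enumerate}
\item We have $u=\chi Y+v$, where $v[\cdot]\in C([0,T];\cH)$, the function $Y(t)$ is smooth for $t<T$, and $\partial_tY$ is bounded outside every neighbourhood of $a$.
\item If $s>\frac d2$, then as $r:=T-t+|x-a|^2\to0$,
\begin{equation}\label{profile}
u(t,x)=\Phi\left(\Big(T-t+\frac{b_*|x-a|^2}{\sqrt{|\log r|}}\Big)\Big(1+O\big(|\log r|^{-\frac12}\big)\Big)\right).
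\end{equation}
Outside every neighbourhood of $a$, $f(u)$ stays bounded and $u(t)$ converges uniformly as $t\to T$.
\item In (A) with $d\ge4$, where $u(t)$ need not be bounded, \eqref{profile} holds with $Y$ in place of $u$.
\end{enumerate}
\end{theorem}

\begin{remark}
The data contain no logarithm and may be far from radial. The solution forgets both $\eps$ and $g$. For \eqref{power} the constant is
\[
b_*=\frac18\sqrt{\frac{(p-1)(3p+1)}{(d+2)\,p\,(p+1)}}\,.
\]
\end{remark}

\begin{remark}
Letting $t\to T$ in \eqref{profile} gives the final profile. For the MEMS plate with $p=2$ the gap at the moment of touchdown is
\[
1-u(T,x)\sim\frac38\Big(\frac{5\Lambda}{d+2}\Big)^{\frac13}\frac{|x-a|^{4/3}}{\big|\log|x-a|\big|^{1/3}},\qquad x\to a,
\]
whatever the damping $c_1$ and the tension $c_2$. The theorem does not assert that every singularity is of this form.
\end{remark}

\begin{remark}
We write a smoothed version of $u$ as $\Phi(\phi)$. Low derivatives of $\phi$ are estimated by ordinary differential equations, and high ones by energies whose damping grows with the order. This division is familiar from \cite{FRS,MRRS}, and weights that weaken as the order grows are used in \cite{MRRS}. The logarithm is read off from the Hessian at the blowup point, as was done for parabolic equations in \cite{HNW,CHNW}. As in \cite{DS,CD}, neutral directions are modulated and the instability due to time translation is removed by choosing $T$. We select $T$ and $a$ together, by a topological argument of the type used in \cite{BK,MZ97}. Rough data, the boundary, and the limited smoothness of $f$ are handled by smoothing on a variable scale just below the local self-similar scale.
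\end{remark}

\section{Weights and length scales}

\subsection{Conventions}
In every setting we can fix $\nu$ with
\[
2-2n<\nu<\min\{2,s-\tfrac d2\}.
\]
In (A) this is exactly the subcriticality of $p$. Put
\[
\eta:=\frac1{10(d+s)},\qquad\theta:=\frac12-\eta,\qquad\mu:=\min\Big\{\eta,\frac12\Big(n-1+\frac\nu2\Big)\Big\}>0.
\]
Further constants will be chosen in the order
\[
K,\quad J,\quad k,\quad\gamma,\quad K_1,\dots,K_k,\quad M,\quad\eps_0 ,
\]
and $\delta\le T_0$ is chosen last. A constant is \emph{structural} if it depends only on the equation, the setting, $\chi$, $g$ and the number of derivatives involved. Unless stated otherwise, constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may also depend on $K,J,k,\gamma,K_1,\dots,K_k$, but on nothing else.

We modify $g$ outside $\B_{2r_0}$ so that it becomes a smooth function on $\mathbb T^d=\R^d/2\pi\mathbb Z^d$ which is positive away from $0$. On the torus, $|x-a|$ denotes the distance. Until Section \ref{final}, $T$ and $a$ are free parameters of the form
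\begin{equation}\label{xi}
T=T_0(1-2\eps\xi_0),\qquad a=2\sqrt{\eps T_0}\,[\nabla^2g(0)]^{-1}\xi',\qquad \xi=(\xi_0,\xi')\in\R^{1+d},\quad|\xi|\le1.
\end{equation}

\subsection{The comparison function}
Fix a smooth nondecreasing function $\mathsf m$ with $\mathsf m(\sigma)=\sigma$ for $\sigma\le2$ and $\mathsf m(\sigma)=3$ for $\sigma\ge4$. Define
\[
\sfb(\sigma):=\big(\eps^{-2}-b_*^{-2}\log\mathsf m(\sigma/T_0)\big)^{-\frac12},\qquad\sigma>0.
\]
Then $\sfb\le2\eps$ and $|\sigma^j\sfb^{(j)}|\lesssim\sfb^3$ for $j\geq1$. Moreover $\sfb$ is nondecreasing, so
\begin{equation}\label{slow}
1\le\sfb(\sigma')/\sfb(\sigma)\le(\sigma'/\sigma)^{C\eps^2}\qquad\text{for }\sigma\le\sigma'.
\end{equation}
For $0\le t<T$ let
\[
\lambda:=T-t,\qquad b:=\sfb(\lambda),\qquad\ell:=\sqrt{\lambda/b},\qquad\tau:=b_*^2/b^2=b_*^2\eps^{-2}+\log(T_0/\lambda).
\]
By \eqref{slow} and $T_0\le\eps^M$ we have $b\ge\lambda^{2/M+C\eps^2}$. Hence, for large $M$ and small $\eps_0$,
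\begin{equation}\label{small}
\lambda^\mu\le b^{k+4},\qquad\ell\le b^3.
\end{equation}

Let $q(x):=\sum_i(2-2\cos(x_i-a_i))\simeq|x-a|^2$. The function $(\sigma-\lambda)/\sfb(\sigma)$ has positive derivative on $[\lambda,\infty)$. Thus the equation
\[
w=\lambda+\sfb(w)\,q
\]
defines a smooth function $w\ge\lambda$ on $[0,T)\times\mathbb T^d$. It will turn out to approximate $\Phi^{-1}(u)$. We set
\[
\beta:=\sfb(w),\qquad y:=w/\lambda,\qquad R:=\sqrt{w/\beta},\qquad\rho:=\ell y^\theta.
\]
We call $\{|x-a|\le\ell(t)\}$ the \emph{core}. It shrinks in time, and for $x\ne a$ we put $t_x:=\min\{t\ge0:\ell(t)\le|x-a|\}$.

\begin{lemma}\label{weights}
The following statements hold with structural constants.
\begin{enumerate}
\item $w\lesssim\eps$, \ $y\ge1+q/\ell^2$, \ $\max\{\ell^2,q\}\le R^2\le\ell^2+q$, \ $\ell\le\rho\le y^{-\eta/2}R$, and $w=by^{2\eta}\rho^2$.
\item $\partial_tw=-1+O(\beta^2)\in[-2,-1]$ and $|\nabla^jw|+w|\nabla^j\partial_tw|\lesssim wR^{-j}$. The functions $w,R,\rho$ vary by a bounded factor on balls $B(x,cR(t,x))$, for some $c>0$.
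\item In the core, $y\le3$ and $\beta=b(1+O(b^2))$. For fixed $x\neq a$, the functions $w$ and $\beta$ vary by a bounded factor on $[t_x,T)$.
\item For fixed $x$ and $t'\le t$ we have $\rho(t)/\rho(t')\le(w(t)/w(t'))^\theta\le1$. If $c>0$ and $\eps$ is small in terms of $c$, then, with a constant depending on $c$,
\begin{equation}\label{integral}
\int_0^t\Big(\frac{w(t)}{w(t')}\Big)^c\,\frac{\beta(t')^2\,y(t')^{1/2}}{w(t')}\,dt'\lesssim\beta(t)^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $R^2=\lambda/\beta+q=\ell^2yb/\beta$ and $1\le\beta/b\le y^{C\eps^2}$. This gives (1). It also gives (3), because $R^2\le2\ell^2$ in the core and $R^2\simeq q$ for $t\ge t_x$.

For (2), differentiate the defining equation:
\[
\partial_tw=-\frac1{1-q\sfb'(w)},\qquad\nabla w=\frac{\sfb(w)\nabla q}{1-q\sfb'(w)},\qquad0\le q\sfb'(w)\lesssim\beta^2 .
\]
Since $|\nabla^jq|\lesssim R^{2-j}$, the derivative bounds follow by induction on $j$. They imply $|\nabla R|\lesssim1$, whence the last claim in (2).

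For (4), note that $\rho=\lambda^\eta b^{-1/2}w^\theta$ and that $\lambda^\eta b^{-1/2}$ decreases in time. On the set of $t'$ where $2^iw(t)\le w(t')<2^{i+1}w(t)$ we have $\lambda(t')\le2^{i+1}w(t)$. So the integral of $y^{1/2}/w=(\lambda w)^{-1/2}$ over this set is at most $2\sqrt2$. By \eqref{slow} the set contributes $O(2^{-ic/2}\beta(t)^2)$ to \eqref{integral}, and we sum over $i\ge0$.
\end{proof}

We write $F\in S^m(A)$ if $|\nabla^jF|\lesssim A\rho^{-j}$ for $0\le j\le m$. Clearly $S^m(A)S^m(A')\subseteq S^m(AA')$.

\section{Reduction to a first-order system}

\subsection{Smoothing on a variable scale}
Let $\gamma:=\mu/(k+|\nu|)$ and $h:=w^{1/2+\gamma}$. Then $h\le\sqrt{2\eps}\,R$ and $h^2\le w$. By Lemma \ref{weights},
\[
|\nabla h|\lesssim\sqrt\eps,\qquad|\nabla^jh|\lesssim h^{1-j},\qquad|\nabla^j\partial_th|\lesssim h^{-1-j}.
\]
Choose $\zeta\in C_c^\infty(\B_1)$ with integral one and vanishing moments of orders $1,\dots,s-1$, and put
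\[
\mathcal M_tF(x):=\int_{\R^d}\mathcal K(t,x,x')F(x')\,dx',\qquad\mathcal K:=h(t,x)^{-d}\zeta\Big(\frac{x-x'}{h(t,x)}\Big).
\]
This operator reproduces polynomials of degree less than $s$, and
\begin{equation}\label{kernel}
|\nabla_x^j\mathcal K|+h^2|\nabla_x^j\partial_t\mathcal K|\lesssim h^{-d-j}\,\mathbf 1_{|x-x'|\le h}.
\end{equation}
Fix $\tilde\chi\in C_c^\infty(\B_{3r_0})$ equal to $1$ on $\B_{2r_0}$. For a function $v$ on $\Omega$ we regard $\tilde v:=\tilde\chi v$ as a function on $\mathbb T^d$ and set
\[
V:=\mathcal M_t\tilde v,\qquad v^\sharp:=\tilde v-V.
\]

\begin{lemma}\label{moll}
Suppose that $\|v[t]\|_\cH\le1$. Then, with structural constants,
\begin{equation}\label{V}
|\nabla^jV|+|\nabla^{j+2}V|+|\nabla^j\partial_tV|\lesssim h^{\nu-2-j},\qquad j\ge0.
\end{equation}
If $\nu<0$, then also $|V|\lesssim h^\nu$. On each ball $B=B(x,h(t,x))$,
\begin{equation}\label{sharp}
\sum_{j\le s}h^j\|\nabla^jv^\sharp\|_{L^2(B)}\lesssim h^s\|\nabla^s\tilde v\|_{L^2(3B)}.
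\end{equation}
Finally,
\begin{equation}\label{gain}
h^\nu\le w^{1-n+\mu},\qquad h^{\nu-j}\le b^4w^{1-n}\rho^{-j}\quad\text{for }1\le j\le k.
\end{equation}
\end{lemma}

\begin{proof}
By the choice of $\nu$, the space $H^{s-2}(\mathbb T^d)$ embeds in $L^m$ with $\frac dm=\min\{\frac d2,2-\nu\}$. So the averages of $|\tilde v|$, $|\nabla^2\tilde v|$ and $|\partial_t\tilde v|$ over $B$ are $O(h^{\nu-2})$. By Poincar\'e's inequality there is an affine function $Q$ such that the average of $|\tilde v-Q|$ over $B$ is $O(h^\nu)$. The kernels $\nabla_x^{j+2}\mathcal K$ and $\nabla_x^j\partial_t\mathcal K$ annihilate $Q$, and \eqref{V} follows from \eqref{kernel}. If $\nu<0$, the Sobolev embedding of $H^s$ shows that the average of $|\tilde v|$ is $O(h^\nu)$.

For \eqref{sharp}, use Poincar\'e's inequality to choose a polynomial $Q$ of degree less than $s$ with
\[
\sum_{j\le s}h^j\|\nabla^j(\tilde v-Q)\|_{L^2(3B)}\lesssim h^s\|\nabla^s\tilde v\|_{L^2(3B)} .
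\]
Then apply \eqref{kernel} to $v^\sharp=(1-\mathcal M_t)(\tilde v-Q)$.

For $0\le j\le k$, the choice of $\gamma$ and $w\le1$ give $h^{\nu-j}\le w^{1-n+\mu-j/2}$. By Lemma \ref{weights}(1) the right-hand side equals $\lambda^\mu b^{-j/2}y^{\mu-j\eta}w^{1-n}\rho^{-j}$. Now use \eqref{small} and $\mu\le\eta$.
\end{proof}

\subsection{Decomposition of the solution}
Let $u$ be the maximal solution with $\|u[0]-\mathbf u_*\|_\cH<\delta$. We define $Y$ on $\mathbb T^d$, and $v$ on $\Omega$, by
\begin{equation}\label{Y}
PY=f(U),\qquad U:=Y+V,\qquad v:=u-\chi Y,\qquad Y[0]=(\Phi(\phi_*),-\Phi'(\phi_*)).
\end{equation}
Since $u$ is given and $V=\mathcal M_t(\tilde\chi u-\chi Y)$, this is a semilinear equation for $Y$. The operator $\mathcal M_t$ maps $L^2$ to $C^\infty$, and $f$ is smooth on the open interval $\Phi((0,\infty))$, which contains the range of $U(0)$ if $\delta$ is small. Hence \eqref{Y} has a unique local solution. It is $C^2$ in $t$ with values in $C^\infty(\mathbb T^d)$ and depends continuously on $\xi$ and $u[0]$. By Moser's and Gronwall's inequalities it persists for $t<T$ as long as $u$ exists, $v$ is bounded in $L^2$, and the values of $U$ stay in a compact subset of $\Phi((0,\infty))$.

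\subsection{First-order system}
We introduce $\phi>0$ and $\psi$ by
\[
U=\Phi(\phi),\qquad\partial_tY=\Phi'(\phi)(\psi-1).
\]
Differentiating both relations and using \eqref{Phi} and \eqref{Y}, we find
\begin{equation}\label{system}
\partial_t\phi=-1+\psi+e_1,\qquad\phi\,\partial_t\psi=-n\psi(2-\psi)+\mathcal B[\phi]+e_2,
\end{equation}
where
\[
\mathcal B[\phi]:=-\frac{\phi\,\Delta^2(\Phi(\phi))}{\Phi'(\phi)},\qquad e_1:=\frac{\partial_tV}{\Phi'(\phi)},\qquad e_2:=n(\psi-1)e_1+\frac{\phi\,(\Delta^2V-LY)}{\Phi'(\phi)} .
\]
The terms linear in $\psi$ cancel in the equation for the predicted blowup time
\[
\Theta:=t+\phi+\frac{\phi\psi}{2n+1}.
\]
Indeed, \eqref{system} gives
\begin{equation}\label{Theta}
(2n+1)\partial_t\Theta=\mathcal B[\phi]+(n+1)\psi^2+(2n+1+\psi)e_1+e_2 .
\end{equation}
We record the Taylor coefficients of $\Theta$ at $a$ in $X=(X_0,X')$ and a symmetric matrix $N$:
\[
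X_0:=\frac{\Theta(t,a)-T}\lambda,\qquad X':=\frac\ell\lambda\nabla\Theta(t,a),\qquad N:=\frac{\ell^2}{2\lambda}\nabla^2\Theta(t,a).
\]

At $t=0$ we have $\beta=\eps(1+O(\eps^2))$ and $|a|\lesssim\eps\ell$. Since $g\simeq|x|^2$, it follows, with structural constants, that
\begin{equation}\label{init1}
\phi_*\simeq w,\qquad|\nabla^j\phi_*|\lesssim wR^{-j}\qquad\text{at }t=0.
\end{equation}
Because $\|v[0]\|_\cH<\delta$, we can choose $\delta$ so small that, for all $\xi$,
\begin{equation}\label{init2}
\|\phi(0)-\phi_*\|_{C^J}+\|\psi(0)\|_{C^J}\le T_0^2 .
\end{equation}
Then \eqref{xi} yields
\begin{equation}\label{init3}
X(0)=2\eps\xi+O(\eps^2),\qquad N(0)=\tfrac12\nabla^2g(0)+O(\eps).
\end{equation}

\subsection{The bootstrap}
The integers $J$ and $k$ will satisfy
\begin{equation}\label{Jk}
\eta J\ge d,\qquad k\ge2J+8,\qquad\eta k\ge2(n+d).
\end{equation}
For $J<j\le k$ put
\[
\alpha_j:=\min\Big\{n-1+\theta\Big(j-\frac d2\Big),\frac{k-j}2\Big\}\ge0,\qquad\omega_j:=\lambda^{n-1}\ell^{j-d/2}y^{\alpha_j}.
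\]
With $Z:=\partial_tY+i\Delta Y$, define
\[
E_j^2:=\|\omega_j\nabla^jY\|^2_{L^2(\mathbb T^d)}+\lambda^2\|\omega_j\nabla^jZ\|^2_{L^2(\mathbb T^d)}.
\]
Consider the bounds
\begin{align}
&K^{-1}w\le\phi\le Kw,\qquad|\nabla^j\phi|\le K_jw\rho^{-j}\quad(1\le j\le J),\label{B1}\\
&|\nabla^j\psi|\le\rho^{-j}\quad(0\le j\le J),\label{B2}\\
&E_j\le K_j\quad(J<j\le k),\label{B3}\\
&\|v[t]\|_\cH\le1.\label{B4}
\end{align}
In (A) with $d\ge5$ we include the bound $\|v\|_{L^{\bar q}([0,t];L^{\bar r})}\le1$ in \eqref{B4}.

\begin{prop}\label{boot}
The constants can be chosen so that \eqref{B1}--\eqref{B4} hold strictly at $t=0$ and the following is true. If \eqref{B1}--\eqref{B4} and $|X|\le b$ hold on $[0,t_1]$, where $0\le t_1<T$, then \eqref{B1}--\eqref{B4} hold strictly on $[0,t_1]$.
\end{prop}

This is the content of Lemmas \ref{energy}, \ref{psi}, \ref{close} and \ref{rough} below, whose proofs also cover the claim at $t=0$. In the next three sections we work under the hypotheses of the proposition.

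\section{Energy estimates for the high derivatives}

By \eqref{Jk}, the minimum defining $\alpha_j$ is attained by its first entry if $j\le\frac k2+d$. Moreover $-\frac12\le\alpha_{j+1}-\alpha_j\le\theta$. Therefore
\begin{equation}\label{omega}
\omega_j\le w^{n-1}\rho^{j-d/2},\qquad\omega_j\le\rho^{j-i}\omega_i\quad(J<i\le j),\qquad\omega_j\le\ell^{-1}y^{1/2}\omega_{j+1},
\end{equation}
with equality in the first bound for $j\le\frac k2+d$.

\begin{lemma}\label{point}
For $1\le i\le\frac k2$ we have $|\nabla^iU|\le Cw^{1-n}\rho^{-i}$. If $i\le J$, then $C$ does not depend on $K_{J+1},\dots,K_k$. If $i>J$, it does not depend on $K_{i+d+1},\dots,K_k$.
\end{lemma}

\begin{proof}
For $i\le J$ this follows from \eqref{B1} and the chain rule. For $i>J$, Sobolev's inequality on $B(x,c\rho)$, Lemma \ref{weights}(2) and the equality in \eqref{omega} give
\[
|\nabla^iY(x)|\lesssim\sum_{m=0}^d\rho^{m-d/2}\|\nabla^{i+m}Y\|_{L^2(B(x,c\rho))}\lesssim w^{1-n}\rho^{-i}\sum_{m=0}^dE_{i+m}
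\]
with structural constants. By \eqref{V} and \eqref{gain}, $|\nabla^iV|\le w^{1-n}\rho^{-i}$ for $2\le i\le k$.
\end{proof}

\begin{lemma}\label{energy}
If $J$ is large in terms of $K$, and $K_{J+1},\dots,K_k$ are chosen successively large, then $E_j\le\frac12K_j$ for $J<j\le k$.
\end{lemma}

\begin{proof}
We have $\lambda\partial_t\log\ell=-\frac12+O(\eps^2)$ and $\lambda\partial_t\log y\le1$. Hence
\[
\lambda\partial_t\log\omega_j\le-(n-1)-(j-\tfrac d2)(\tfrac12-C\eps^2)+\alpha_j\le-\tfrac14\eta j.
\]
The weight $\omega_k$ does not depend on $x$. For $j<k$, Lemma \ref{weights}(2) and \eqref{omega} give
\[
\lambda|\nabla\omega_j|\lesssim\frac{\lambda y^{1/2}}{\ell R}\,\omega_{j+1}=\sqrt{b\beta}\,\omega_{j+1}\le2\eps\,\omega_{j+1}.
\]
Now $\partial_tY=\operatorname{Re}Z$ and $\partial_tZ=i\Delta Z+f(U)-LY$. Also $|f'(U)|\le n(n+1)K^2\lambda^{-2}$, and $|\nabla^jLY|\le C(|\nabla^jZ|+|\nabla^jY|)$ with $C$ independent of $j$. One integration by parts in the term $i\Delta Z$ yields
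\begin{equation}\label{dE}
\frac\lambda2\frac d{dt}E_j^2\le-\Big(\frac{\eta j}4-C_0\Big)E_j^2+\Big(C\eps E_{j+1}+\lambda^2\|\omega_jF_j\|_{L^2}\Big)E_j ,
\end{equation}
where $F_j:=\nabla^j(f(U))-f'(U)\nabla^jY$ and $E_{k+1}:=0$. The constant $C_0$ depends only on $n$, $K$ and $L$. We fix $J$ with $\eta J\ge\max\{d,4(C_0+1)\}$, and then $k$ according to \eqref{Jk}.

Below, $C_j$ denotes constants independent of $K_j,\dots,K_k$. The function $F_j$ is the sum of $f'(U)\nabla^jV$ and of terms
\[
f^{(m)}(U)\nabla^{j_1}U\cdots\nabla^{j_m}U,\qquad m\ge2,\quad j_1\ge\dots\ge j_m\ge1,\quad\textstyle\sum_i j_i=j .
\]
For $i\ge2$ we have $j_i\le\frac j2\le\frac k2$ and $j_i+d<j$. By \eqref{Phi} and Lemma \ref{point}, such a term is bounded by $C_jw^{-2}\rho^{j_1-j}|\nabla^{j_1}U|$. Splitting $U=Y+V$ when $j_1>J$, we obtain
\[
|F_j|\le C_jw^{-2}\Big(w^{1-n}\rho^{-j}+\sum_{J<i<j}\rho^{i-j}|\nabla^iY|\Big).
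\]
By \eqref{omega},
\[
\lambda^2\|\omega_jF_j\|_{L^2}\le C_j\Big(\|y^{-2}\rho^{-d/2}\|_{L^2}+\sum_{J<i<j}E_i\Big)\le C_j .
\]
Here $\int y^{-4-\theta d}\ell^{-d}dx\lesssim1$ because $y\ge1+q/\ell^2$ and $4+\theta d>\frac d2$.

At $t=0$, \eqref{init1} gives $|\nabla^jY|+\lambda|\nabla^jZ|\le C_jw^{1-n}R^{-j}$. By Lemma \ref{weights}(1) and $\eta j\ge d$ we get $E_j(0)^2\le C_j\int y^{-\eta j}\ell^{-d}dx\le C_j$.

For small $\eps$ we have $C\eps E_{j+1}\le1$, and \eqref{dE} gives $E_j\le\max\{E_j(0),C_j+1\}$. We choose $K_j$ larger than twice this bound.
\end{proof}

\section{The modulation equations}

\subsection{Pointwise estimates}
We first check that
\begin{equation}\label{errors}
\mathcal B[\phi]\in S^J(b^2y^{4\eta}),\qquad e_1,e_2\in S^J(b^4y^{4\eta}).
\end{equation}
By \eqref{B1}, $1/\Phi'(\phi)\in S^J(w^n)$. By Lemma \ref{point}, $\Delta^2U\in S^J(w^{1-n}\rho^{-4})$. As $w\rho^{-2}=by^{2\eta}$, the first claim follows. By \eqref{V} and \eqref{gain},
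\[
V,\ \Delta V,\ \partial_tV\in S^J(b^4w^{1-n}\rho^{-2}),\qquad\Delta^2V\in S^J(b^4w^{1-n}\rho^{-4}).
\]
This handles $e_1$ and the term with $\Delta^2V$. Finally, $\partial_tY,U\in S^J(w^{-n})$ and $\Delta U\in S^J(w^{1-n}\rho^{-2})$, so $LY\in S^J(w^{-n}y^{2\eta})$. Its contribution to $e_2$ lies in $S^J(wy^{2\eta})$, and $w\le w^\mu\le b^4y^\eta$ by \eqref{small}. This proves \eqref{errors}.

\begin{lemma}\label{psi}
We have $\psi\in S^J(\beta^2)$ and $\partial_t\phi+1\in S^J(\beta^2y^{1/2})$. In particular \eqref{B2} holds strictly. The function $\varphi(t,z):=\lambda^{-1}\phi(t,a+\ell z)$ satisfies
\begin{equation}\label{core}
\|\varphi-1-z\cdot Nz\|_{C^J(|z|\le1)}\lesssim b .
\end{equation}
\end{lemma}

\begin{proof}
We show $|\nabla^j\psi|\lesssim\beta^2\rho^{-j}$ by induction on $j$. By \eqref{system}, \eqref{errors} and the induction hypothesis,
\[
\partial_t\nabla^j\psi+A_j\nabla^j\psi=O(\beta^2y^{1/2}w^{-1}\rho^{-j}),
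\]
where $A_0=n(2-\psi)/\phi$ and $A_j=2n(1-\psi)/\phi$ for $j\ge1$. We have $A_j\ge n/(Kw)$. For $j=0$ this follows from \eqref{B2}, and for $j\ge1$ from the bound $|\psi|\le\frac12$, which is then known. Since $|\partial_tw|\le2$,
\[
\exp\Big(-\int_{t'}^tA_j\Big)\le\Big(\frac{w(t)}{w(t')}\Big)^{n/(2K)} .
\]
Lemma \ref{weights}(4) bounds the Duhamel integral by $O(\beta^2\rho^{-j})$. The initial value contributes no more, by \eqref{init2} and \eqref{slow}. This closes the induction, and the claim on $\partial_t\phi$ follows from \eqref{system}.

Let $3\le j\le J$. We integrate $\partial_t\nabla^j\phi$ in time, using Lemma \ref{weights}(4) with $c=\theta j-1>0$. This gives
\[
|\nabla^j\phi|\lesssim\eps+\beta^2w\rho^{-j}.
\]
Since $\ell^j/\lambda\le\ell/b\le b^2$ by \eqref{small}, we get $|\nabla_z^j\varphi|\lesssim b^2$ for $|z|\le1$. Moreover $\Theta-t-\phi\in S^J(\beta^2w)$, so
\[
\varphi(t,0)=1+X_0+O(b^2),\qquad\nabla\varphi(t,0)=X'+O(b^2),\qquad\nabla^2\varphi(t,0)=2N+O(b^2).
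\]
Taylor's formula and $|X|\le b$ give \eqref{core}.
\end{proof}

\subsection{The law for the Hessian}
On positive definite symmetric matrices define
\[
\Gamma(N):=\frac{(\tr N)^2+2\tr(N^2)}{4(d+2)}-\frac12\log\det N,\qquad\text{so that}\quad\nabla\Gamma(N)=\frac{(\tr N)I+2N}{2(d+2)}-\frac12N^{-1}.
\]
The function $\Gamma$ is strictly convex and has compact sublevel sets. Its only critical point is $I$, and its Hessian there is at least $\frac12+\frac1{d+2}$. A dot will denote $\frac d{d\tau}=\lambda\frac d{dt}$.

\begin{lemma}\label{mod}
The matrix $N$ stays in the compact set $\mathcal N:=\{\Gamma\le\Gamma(\frac12\nabla^2g(0))+1\}$, and
\begin{align}
\dot X_0&=X_0+O(b^2),\qquad\dot X'=\tfrac12X'+O(b^2),\label{Xeq}\\
\dot N&=-\tau^{-1}N\,\nabla\Gamma(N)\,N+O(\tau^{-3/2}).\label{Neq}
\end{align}
\end{lemma}

\begin{proof}
At $x=a$ we have $y=1$, $\beta=b$ and $\rho=\ell$. By \eqref{Theta}, \eqref{errors} and Lemma \ref{psi},
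\[
\ell^j\nabla^j\partial_t\Theta(t,a)=\frac{b^2}{2n+1}\nabla_z^j\mathcal B[\varphi](0)+O(b^4),\qquad j\le2 .
\]
Here we used the scaling identity $\mathcal B[\phi](a+\ell z)=\lambda^2\ell^{-4}\mathcal B[\varphi](z)=b^2\mathcal B[\varphi](z)$. Since $\dot\lambda=-\lambda$ and $\dot b=-b/(2\tau)$, we obtain \eqref{Xeq} and
\[
\dot N=\frac N{2\tau}+\frac{b^2}{2(2n+1)}\nabla_z^2\mathcal B[\varphi](0)+O(b^4).
\]
The matrix $\nabla_z^2\mathcal B[\varphi](0)$ is a smooth function of the $6$-jet of $\varphi$ at $0$, and $|N|\lesssim1$ by \eqref{B1} and \eqref{B2}. By \eqref{core} we may replace $\varphi$ by $Q=1+z\cdot Nz$ at the cost of $O(b)$. The chain rule gives
\[
\Delta^2(\Phi(Q))=4\Phi''(Q)\big[(\tr N)^2+2\tr(N^2)\big]+16\Phi'''(Q)\,z\cdot\big[(\tr N)N^2+2N^3\big]z+16\Phi''''(Q)|Nz|^4 .
\]
By \eqref{Phi}, the first term contributes a constant to $\mathcal B[Q]$. The last one contributes $O(|z|^4)$. Therefore
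\[
\nabla_z^2\mathcal B[Q](0)=-32n(n+1)\big[(\tr N)N^2+2N^3\big].
\]
Inserting $b^2=b_*^2/\tau$ and the value of $b_*$, we arrive at
\[
\dot N=\frac1{2\tau}\Big[N-\frac{(\tr N)N^2+2N^3}{d+2}\Big]+O(\tau^{-3/2}).
\]
This is \eqref{Neq} as long as $N$ is positive definite. While $N\in\mathcal N$, it implies
\begin{equation}\label{Lyap}
\frac d{d\tau}\Gamma(N)=-\tau^{-1}\big|N^{1/2}\nabla\Gamma(N)N^{1/2}\big|^2+O(\tau^{-3/2}).
\end{equation}
As $\tau\gtrsim\eps^{-2}$, the error has integral $O(\eps)$. By \eqref{init3}, $N$ cannot reach the boundary of $\mathcal N$.
\end{proof}

\subsection{Outside the core}
\begin{lemma}\label{close}
For suitable structural constants $K,K_1,\dots,K_J$, the bounds \eqref{B1} hold strictly. Moreover, for $t\ge t_x$,
\begin{equation}\label{frozen}
|(\phi-w)(t,x)-(\phi-w)(t_x,x)|\lesssim\beta^2w .
\end{equation}
\end{lemma}

\begin{proof}
The bounds $\phi\simeq w$ and $|\nabla^j\phi|\lesssim w\rho^{-j}$ hold with structural constants at $t=0$, by \eqref{init1} and \eqref{init2}. They also hold with structural constants in the core, by \eqref{core} and $N\in\mathcal N$, once $\eps$ is small.

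Let $t\ge t_x$. By Lemma \ref{weights}(3), $\int_{t_x}^ty^{1/2}dt'\lesssim w^{1/2}\lambda(t_x)^{1/2}\lesssim w$. Since $\rho$ decreases in time, Lemma \ref{psi} yields
\begin{equation}\label{drift}
\big|\nabla^j(\phi-\lambda)(t,x)-\nabla^j(\phi-\lambda)(t_x,x)\big|\lesssim\beta^2w\rho^{-j},\qquad0\le j\le J,
\end{equation}
where the right-hand side is evaluated at $(t,x)$. As $\beta\le2\eps$, the structural bounds on $\nabla^j\phi$, $j\geq1$, carry over from time $t_x$ to time $t$.

For $j=0$, we claim that $\phi-\lambda\simeq w$ at time $t_x$, with structural constants. If $t_x>0$, this is \eqref{core} at $|z|=1$. If $t_x=0$, then $|x-a|\ge\ell(0)$, so $\eps g(x)\simeq w\ge T$, while $\phi-\lambda=\eps g+O(\eps T_0)$. By \eqref{drift} the claim persists up to time $t$. As $0<\lambda\le w$, we get $\phi\simeq w$ with structural constants.

Finally, \eqref{frozen} follows from \eqref{drift}, from $\partial_t(w-\lambda)=O(\beta^2)$, and from $t-t_x\le\lambda(t_x)\lesssim w$.
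\end{proof}

\section{Nonlinear estimates for the rough part}

\begin{lemma}\label{rough}
The bound \eqref{B4} holds strictly. If $s>\frac d2$, then
\begin{equation}\label{uphi}
u=\Phi\big(\phi\,(1+O(w^\mu))\big)\qquad\text{on }\B_{r_0},
\end{equation}
and in (D) we have $1-u\gtrsim\eps^{1-n}$ for $|x|\ge r_0/4$. If the hypotheses of Proposition \ref{boot} hold for all $t_1<T$, then $v[t]$ converges in $\cH$ as $t\to T$.
\end{lemma}

\begin{proof}
Choose $\chi_1\in C_c^\infty(\B_{r_0})$ equal to $1$ on $\B_{r_0/2}$. On $\B_{r_0}$ we have $u=U+v^\sharp$. By \eqref{Y}, $Pv=f(0)+G_{\rm in}+G_{\rm cut}+G_{\rm out}$, where
\begin{align*}
G_{\rm in}&=\chi_1\big(f(U+v^\sharp)-f(U)\big),\\
G_{\rm cut}&=(\chi_1-\chi)f(U)-\chi_1f(0)-[P,\chi]Y,\\
G_{\rm out}&=(1-\chi_1)(f(u)-f(0)).
\end{align*}

\emph{Step 1: The cutoff terms.} Where $|x|\ge r_0/4$ we have $R\simeq1$. Hence $w\simeq\beta\simeq\eps$ and $\rho^{-1}\lesssim\lambda^{-\eta}$ there. By \eqref{B1}, \eqref{B2} and \eqref{V}, in this region
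\begin{equation}\label{outer}
|\nabla^jU|+|\nabla^jY|\lesssim\eps^{-C}\lambda^{-j\eta}\quad(j\le s+1),\qquad|\partial_tY|\lesssim\eps^{-n}.
\end{equation}
Here and below the exponent $C$ does not depend on $M$. The commutator $[P,\chi]$ is a spatial operator of order three. Thus $\|G_{\rm cut}\|_{H^{s-2}}\lesssim\eps^{-C}\lambda^{-1/2}$.

\emph{Step 2: The inner term for $s>\frac d2$.} Since $|\nabla h|$ is small, Vitali's lemma gives a cover of $\mathbb T^d$ by balls $B=B(x,h(t,x))$ such that the balls $3B$ have bounded overlap. On each of them $h$ and $w$ vary by a bounded factor. The norm
\[
\|F\|_B:=\sum_{j\le s}h^{j-d/2}\|\nabla^jF\|_{L^2(B)}
\]
is a rescaled $H^s(\B_1)$ norm. So it controls the supremum and is submultiplicative up to a constant. By \eqref{sharp} and \eqref{gain}, $\|v^\sharp\|_B\lesssim h^\nu\le w^{1-n+\mu}$. Thus $|\phi^{n-1}v^\sharp|\lesssim w^\mu\lesssim\eps^\mu$, which proves \eqref{uphi}.

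By homogeneity,
\[
f(U+v^\sharp)-f(U)=\phi^{-2}v^\sharp\,\mathcal F(\phi^{n-1}v^\sharp)
\]
for a fixed function $\mathcal F$ which is smooth near $0$. Since $h\le y^\eta\rho$, \eqref{B1} shows that $\|\phi^c\|_B\lesssim w^cy^{\eta s}$ for each fixed $c\in\R$. Moser's inequality now gives
\[
\|f(U+v^\sharp)-f(U)\|_B\lesssim w^{-2}y^{2\eta s}\|v^\sharp\|_B .
\]
We use \eqref{sharp} and sum the squares over the cover. As $2\eta s+2\gamma\le1$, we obtain
\begin{equation}\label{inner}
\|G_{\rm in}\|_{H^{s-2}}\lesssim\sup_x\big(w^{-2}y^{2\eta s}h^2\big)\,\|\tilde v\|_{H^s}\lesssim\lambda^{-1+2\gamma}.
\end{equation}

\emph{Step 3: The outer term for $s>\frac d2$.} By \eqref{outer} and \eqref{B4}, $|u|\lesssim\eps^{-C}$ for $|x|\ge r_0/4$. In (D) we also have $\partial_tv\in H^2\subset L^\infty$, so $|\partial_tu|\lesssim\eps^{-n}$ there. Initially $1-u\gtrsim\eps^{1-n}$ in this region, and this persists because $T\lesssim\eps^M$.

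Let $\hat u$ be $u$ times a smooth cutoff with values in $[0,1]$ which vanishes on $\B_{r_0/4}$ and equals $1$ outside $\B_{r_0/2}$. Moser's inequality (for $s=2$, the Lipschitz bound for $f$) and \eqref{outer} give
\[
\|G_{\rm out}\|_{H^{s-2}}\lesssim\|f(\hat u)-f(0)\|_{H^{s-2}}\lesssim\eps^{-C}\|\hat u\|_{H^{s-2}}\lesssim\eps^{-C}\lambda^{-1/2}.
\]
In (D) all three source terms belong to $H_0^2$, since $u\in H_0^2$. Their norms are integrable on $[0,T)$, and Duhamel's formula yields
\[
\|v[t]\|_\cH\lesssim\delta+\|\mathbf z(t)\|_\cH+T_0^{2\gamma}+\eps^{-C}T_0^{1/2}.
\]
For large $M$ the right-hand side tends to zero with $\eps$. The same formula gives the convergence of $v[t]$.

\emph{Step 4: Setting (A) with $d\ge4$.} Let $W$ be the sum of $|v|$ and its Hardy--Littlewood maximal function. On $\B_{r_0}$ we have $|v^\sharp|\lesssim W$. Hence
\[
|G_{\rm in}|+|G_{\rm out}|\lesssim\big(w^{-2}|v^\sharp|+\eps^{-C}\big)\mathbf 1_{\B_{2r_0}}+W^p.
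\]
As in \eqref{inner}, the bound \eqref{sharp} gives $\|w^{-2}v^\sharp\|_{L^2}\lesssim\lambda^{-1+2\gamma}$. If $d=4$, then $\|W^p\|_{L^2}\lesssim\|v\|_{H^2}^p$, and we conclude as in Step 3. If $d\ge5$, we use $W^p\le W+W^{\bar p}$. By the maximal inequality and \eqref{B4},
\[
\|W\|_{L_t^1L_x^2}\lesssim T_0,\qquad\|W^{\bar p}\|_{L_t^2L_x^{2d/(d+2)}}\lesssim T_0^{\frac12-\frac{\bar p}{\bar q}}\|v\|^{\bar p}_{L_t^{\bar q}L_x^{\bar r}}\le T_0^{\frac12-\frac{\bar p}{\bar q}} .
\]
The exponent is positive, so \eqref{Str} gives both the strict bound and the convergence.
\end{proof}

The proof of Proposition \ref{boot} is complete. There is no circularity in the choice of constants, because $K,K_1,\dots,K_J$ are structural.

\section{Proof of the main theorem}\label{final}

\subsection{The translation instabilities}
By \eqref{Xeq}, $X$ tends to grow. This growth reflects the translation symmetries and is removed by the choice of $(T,a)$.

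\begin{lemma}\label{shoot}
There is $\xi$ such that $u$ and $Y$ exist on $[0,T)$ and satisfy $|X|<b$ and \eqref{B1}--\eqref{B4} there.
\end{lemma}

\begin{proof}
Let $t_*(\xi)$ be the supremum of those $t\in[0,T]$ for which $u$ and $Y$ exist and $|X|<b$ on $[0,t)$. By Proposition \ref{boot} and continuity, \eqref{B1}--\eqref{B4} hold on $[0,t_*)$.

Suppose that $t_*<T$ for every $\xi$. By \eqref{B1} and \eqref{B4}, $U$ stays in a compact subset of $\Phi((0,\infty))$ and $V$ is bounded in every $C^m$ on $[0,t_*)$. Thus $Y[t]$ is bounded in every Sobolev space, and $u[t]=\chi Y[t]+v[t]$ is bounded in $\cH$. In (D), Lemma \ref{rough} keeps $1-u$ away from zero. Hence $u$ and $Y$ exist beyond $t_*$, and $|X(t_*)|\ge b(t_*)$.

Either $t_*=0$ and $|X(0)|>b(0)$, or $|X|=b$ at $t_*$. In the second case \eqref{Xeq} gives
\[
\frac d{d\tau}\big(|X|^2-b^2\big)\ge b^2-O(b^3)>0\qquad\text{at }t_* .
\]
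In both cases continuous dependence on $\xi$ shows that $t_*$ is continuous at $\xi$. So $\Xi(\xi):=X(t_*)/|X(t_*)|$ is a continuous map from the closed unit ball of $\R^{1+d}$ to the unit sphere. For $|\xi|=1$, \eqref{init3} gives $t_*=0$ and $\Xi(\xi)=\xi+O(\eps)$. Thus $-\Xi$ has no fixed point, which contradicts Brouwer's theorem.
\end{proof}

\subsection{The profile}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\xi$ from Lemma \ref{shoot}. Part (1) follows from Lemma \ref{rough} and the bound $|\partial_tY|\lesssim w^{-n}$. From now on, constants may depend on the solution.

By \eqref{Lyap}, $\Gamma(N)$ converges as $\tau\to\infty$, and $\int^\infty|\nabla\Gamma(N)|^2\tau^{-1}d\tau<\infty$. Hence $N\to I$ along a sequence. The limit of $\Gamma(N)$ is then $\min\Gamma$, so $N\to I$. Linearizing \eqref{Neq} at $I$, we get for large $\tau$
\[
\frac d{d\tau}|N-I|\le-\Big(\frac12+\frac1{2(d+2)}\Big)\frac{|N-I|}\tau+C\tau^{-3/2}.
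\]
Therefore $N=I+O(\tau^{-1/2})=I+O(b)$.

In the core, \eqref{core} now gives $\phi=\lambda(1+|z|^2+O(b))$. By Lemma \ref{weights}(3), $w$ has the same expansion. Together with \eqref{frozen}, this shows that
\[
\phi=w\,(1+O(\beta))\qquad\text{for }|x-a|\le\ell(0),\quad0\le t<T.
\]
With $r=\lambda+|x-a|^2$ we have $\beta r\lesssim w\le r$. As $r\to0$ we have $\beta^{-2}=b_*^{-2}|\log w|+O(1)$, and so $|\log w|=|\log r|+O(\log|\log r|)$. Since $q=|x-a|^2(1+O(r))$, we conclude that
\[
\phi=\Big(T-t+\frac{b_*|x-a|^2}{\sqrt{|\log r|}}\Big)\Big(1+O\big(|\log r|^{-\frac12}\big)\Big).
\]

If $s>\frac d2$, then \eqref{profile} follows from \eqref{uphi}. In particular $f(u(t,a))\to\infty$, so $T$ is the lifespan. The remaining claims of (2) follow from part (1), the embedding $H^s\subset L^\infty$, and Lemma \ref{rough}.

In (A) with $d\ge4$ we have $\nu<0$. Then $|Y-U|=|V|\lesssim w^{1-n+\mu}$ by Lemma \ref{moll}, which proves (3). In the core $|\partial_tY|\simeq\lambda^{-n}$. Since $n>\frac d4$, the $L^2$ norm of $\partial_tu$ over the core tends to infinity, so $T$ is again the lifespan.

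It remains to prove continuity. We have shown that $T$ is the lifespan and $a$ the only singular point of $u$. So the parameter $\xi$ of Lemma \ref{shoot} is unique. Let a sequence of data converge within the $\delta$-ball, and let $\xi$ be a limit point of the corresponding parameters. If $t_*(\xi)<T$ for the limiting data, then $|X|>b$ at some time, by the proof of Lemma \ref{shoot}. This would persist for nearby data and parameters, which is impossible. Hence $\xi$ is the parameter of the limiting data.
\end{proof}

\end{document}
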